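\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\per}{\mathrm{per}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Almost periodicity for the ILW equation]{Almost periodicity in time for the intermediate long wave equation with small quasiperiodic data}
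\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of Deift's conjecture for the intermediate long wave equation with small analytic or Gevrey quasiperiodic initial data. For every depth and every Diophantine frequency vector, the solution is global, uniformly bounded with all derivatives, quasiperiodic in space, and almost periodic in time. The proof is based on a Floquet theory for the non-local Lax operator, which provides invariant tori for periodic data with bounds independent of the period, and on an iterative reduction of this operator, at a fixed energy, to a Hill operator.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Statements of the results}
Let $h>0$ and $D=-i\partial_x$. The intermediate long wave (ILW) equation of depth $h$ is
\begin{equation}\label{eq_ilw}
\partial_t u=\partial_x\left(D\coth(hD)u-h^{-1}u-u^2\right),\qquad x\in\R.
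\end{equation}
We study it with quasiperiodic initial data $u(0,x)=Q(\omega x)$, where $Q$ is a real function on $\T^d=(\R/2\pi\Z)^d$ and $\omega\in\R^d$ is {\it Diophantine}: for some $\gamma,\tau>0$,
\begin{equation}\label{eq_dioph}
|n\cdot\omega|\ge\gamma|n|^{-\tau},\qquad n\in\Z^d\setminus\{0\},\quad |n|=|n_1|+\ldots+|n_d|.
\end{equation}
A smooth real solution will be called {\it regular} if it is bounded with all derivatives on bounded time intervals, and is almost periodic in $x$ for each $t$. Almost periodicity is always understood in the uniform (Bohr) sense. The multiplier in \eqref{eq_ilw} is well defined on such functions, because $(1+k^2)^{-2}k\coth(hk)$ is the Fourier transform of an integrable function.

\begin{thm}\label{th_main}
Let $h,r>0$, $0<\mu\le1$, and let $\omega\in\R^d$ be Diophantine. There exists $\ep_0=\ep_0(h,r,\mu,\omega)>0$ such that, whenever
$$
\ep:=\sum_{n\ne0}e^{r|n|^\mu}|\widehat Q(n)|\le\ep_0,
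$$
equation \eqref{eq_ilw} has a unique regular solution $u\colon\R^2\to\R$ with $u(0,x)=Q(\omega x)$. It has the following properties.
\begin{enumerate}
\item The function $u$ is almost periodic on $\R^2$.
\item $u(t,x)=F(t,\omega x)$, where $t\mapsto F(t,\cdot)$ is an almost periodic map from $\R$ to $C(\T^d)$.
\item For each $s\ge0$, we have $\sup_{t,x}|\partial_x^s(u-\widehat Q(0))|\le C_s\ep^{1/512}$, where $C_s=C_s(h,r,\mu,\omega)$.
\end{enumerate}
\end{thm}

\begin{rem}\label{rem_normalization}
If $u$ solves \eqref{eq_ilw}, then so does $u(t,x-2ct)+c$, and $\lambda u(\lambda^2t,\lambda x)$ solves the equation of depth $h/\lambda$. We will therefore assume from now on that $\widehat Q(0)=0$ and $h=1/2$. The equation becomes
\begin{equation}\label{eq_ilw2}
\partial_tu=\partial_x(\Lambda u-2u-u^2),\qquad\Lambda:=D\coth(D/2).
\end{equation}
\end{rem}

The Lax operator of \eqref{eq_ilw2} is the self-adjoint operator
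\begin{equation}\label{eq_lax}
L_q=a(D)-q\quad\text{on }L^2(\R),\qquad a(k):=k+e^{-k}.
\end{equation}
Theorem \ref{th_main} will be deduced from a result on periodic data in which the period plays no role. For a closed set $\Sigma\subset\R$, let $\cG$ be the set of its {\it gaps}, that is, bounded components of $\R\setminus\Sigma$. For $G\in\cG$, let $E_G:=1+\sup_{E\in G}|E|$. We call $\Sigma$ {\it homogeneous} if
\begin{equation}\label{eq_homogeneous}
|\Sigma\cap(E-y,E+y)|\ge y/2\qquad\text{for all }E\in\Sigma,\ y>0.
\end{equation}
Put $\alpha:=1/256$, $\|q\|_0:=\sup|q|$, and $\|q\|_s:=\sup_{x}\|q\|_{H^s(x,x+1)}$ for integers $s\ge1$.

\begin{thm}\label{th_periodic}
There are absolute constants $c_*,C>0$ with the following property. Let $q_0$ be a smooth real periodic function of zero mean such that $\Sigma=\spec L_{q_0}$ is homogeneous,
$$
S_s:=\|q_0\|_s+\sum_{G\in\cG}E_G^{2s+1}|G|^\alpha<\infty\quad\text{for all }s\ge1,
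$$
and $S_1\le c_*$. Then there exist a group homomorphism $\chi\colon\R^2\to(\R/\Z)^\cG$ and a function $f\colon(\R/\Z)^\cG\to\R$ satisfying
\begin{equation}\label{eq_f_lipschitz}
|f(\theta)-f(\theta')|\le C\sum_{G\in\cG}E_G^3|G|^\alpha\dist(\theta_G,\theta'_G),
\end{equation}
such that $u=f\circ\chi$ is a regular solution of \eqref{eq_ilw2} with $u(0,\cdot)=q_0$. Moreover, $\sup_t\|u(t,\cdot)\|_s\le C_sS_s$, where $C_s$ depends only on $s$ and on an upper bound for $S_s$.
\end{thm}

\subsection{Overview}
Deift \cite{Deift} asked whether solutions of the KdV equation with almost periodic initial data are almost periodic in time. For small analytic quasiperiodic data with Diophantine frequencies, global existence was proved by Damanik and Goldstein \cite{DG}, and almost periodicity by Binder, Damanik, Goldstein and Luki\'c \cite{BDGL}. The same class of data has since been treated for the defocusing NLS and mKdV equations \cite{FLLZ,LL}. Without restrictions on the data, the conjecture fails \cite{CKV,Zhang}. These proofs of almost periodicity rest on the inverse spectral theory of reflectionless Schr\"odinger and Dirac operators, see \cite{SY}.

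The ILW equation interpolates between KdV ($h\to0$) and the Benjamin--Ono equation ($h\to\infty$). Its integrability goes back to \cite{SAK,KAS}; for the Lax operator in the form \eqref{eq_lax}, see \cite{HKV} and the references there. This operator involves the complex shift $\psi(x)\mapsto\psi(x+i)$, so that the usual transfer matrices, Dirichlet data, and trace formulas are not available. The existing results for non-local equations of this kind with quasiperiodic data concern well-posedness; for Benjamin--Ono, see \cite{AA,Papenburg,Schippa,Wang}. The closest work is the recent preprint of Linares and Zhou \cite{LZ} on ILW with two frequencies. It develops a local theory in Sobolev spaces and also states a global well-posedness theorem for data of any size, which we do not use. To our knowledge, neither almost periodicity in time nor pointwise bounds uniform in time were known for the data of Theorem \ref{th_main}. We make no claims about large data, or about uniformity of $\ep_0$ in $h$.

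The main points of the proof are as follows.
\begin{itemize}
\item For periodic $q$, the operator $L_q$ has exactly one Floquet exponent in the strip $0<\Im\xi<2\pi$ at each energy outside of $\Sigma\cup(\Sigma+2\pi i)$. The corresponding Bloch solution replaces the Weyl solution. It shows that $L_q$ is reflectionless up to a bounded error. On a homogeneous set, this is enough to estimate the resolvent in terms of the spectrum alone.
\item With each gap we associate a Hamiltonian flow, modelled on the action variables of Flaschka and McLaughlin \cite{FM}. We show that it has period one by integrating it with a Darboux transformation. For KdV, the use of such transformations as translations of isospectral sets is classical \cite{McKean}; B\"acklund transformations of ILW appear in \cite{SAK}. The maximum principle then shows that the ILW vector field lies in the closed span of the generators of these flows. No inverse spectral problem has to be solved.
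\item The spectral estimates are obtained one energy at a time. A convergent iteration brings $L_q-E$ to a Hill operator. The transformation is a congruence and not a conjugation, but it preserves the number of negative eigenvalues in each Bloch fibre, which is all that we need. For the Hill operator, we use Eliasson's scheme \cite{Eliasson}. Its application to gap lengths, H\"older continuity, and homogeneity follows the lines of \cite{HA,LYZZ}.
\item We approximate $\omega$ by rational vectors, and keep the estimates uniform by working with a quotient norm on the group of frequencies. This idea is due to Damanik, Goldstein and Luki\'c \cite{DGL}. The passage to the limit requires only \eqref{eq_f_lipschitz}, and no information on the time frequencies.
\end{itemize}

\subsection{Structure of the paper}
Section 2 contains the Floquet theory of $L_q$ and the Darboux transformation. In Section 3, we construct the invariant tori and prove Theorem \ref{th_periodic}. Section 4 verifies its assumptions for periodic approximations of quasiperiodic data. Theorem \ref{th_main} is proved in Section 5.

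\section{Floquet theory of the Lax operator}
\subsection{The distinguished Bloch solution}
Fix a period $\ell$ and let $\Gamma:=(2\pi/\ell)\Z$. Denote by $H^s_\per$ the Sobolev spaces of $\ell$-periodic functions, and by $\av{\cdot}$ the mean value. Potentials $q\in H^1_\per$ are real, except when we speak of holomorphic dependence on $q$. A {\it Bloch function} with exponent $\xi\in\C/\Gamma$ is a function $e^{i\xi x}p(x)$ with $\ell$-periodic $p$. Fourier multipliers act on such functions termwise. With $T:=e^{-D}$, the operator $L_q$ and its transpose are
$$
L_q=D+T-q,\qquad L_q^t=-D+T^{-1}-q.
$$
The operators $L(\xi):=a(D+\xi)-q$ on $L^2_\per$ form a holomorphic family with a fixed domain and compact resolvent, which is $\Gamma$-periodic up to unitary equivalence. We have $\Sigma:=\spec L_q=\bigcup_{\xi\in\R}\spec L(\xi)$, and
\begin{equation}\label{eq_selfadjoint}
L(\xi)^*=L(\bar\xi);\qquad L(\xi)-i\Im\xi\ \text{ is self-adjoint if }\Im\xi\in\pi\Z.
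\end{equation}

We call $\xi\in\C/\Gamma$ a {\it Floquet exponent} at the energy $E$ if $L(\xi)-E$ is not invertible. We count the exponents with algebraic multiplicities and use two standard facts on holomorphic Fredholm families \cite{GS}. First, the number of exponents in a compact region of $\C/\Gamma$ does not change under a deformation of $(E,q)$, as long as none of them lies on the boundary. Second, at a simple exponent $\xi$, the function $\zeta\mapsto(L(\zeta)-E)^{-1}$ has a simple pole with residue $g\mapsto p\av{\tilde pg}$. Here $p$ and $\tilde p$ span the kernels of $L(\xi)-E$ and of its transpose, and
\begin{equation}\label{eq_normalization}
\av{\tilde p\,a'(D+\xi)p}=1.
\end{equation}
Locally, $\xi,p,\tilde p$ can be chosen holomorphic in $(E,q)$. If $q\in H^s_\per$, the equation shows that this holds with $p,\tilde p\in H^{s+1}_\per$ and $Tp,T^{-1}\tilde p\in H^s_\per$.

\begin{lem}\label{lemma_floquet}
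Let $\Omega:=\C\setminus(\Sigma\cup(\Sigma+2\pi i))$.
\begin{enumerate}
\item For $E\in\Omega$, there is exactly one Floquet exponent $\xi=\xi(E;q)$ with $0<\Im\xi<2\pi$. It is simple, and $\Im\xi-\pi$ has the same sign as $\Im E-\pi$. We denote
$$
\psi:=e^{i\xi x}p,\qquad\varphi:=e^{-i\xi x}\tilde p,\qquad w=w(E;q):=\psi\varphi.
$$
\item We have $\partial_E\xi=\av{w}$, and the derivative of $\xi$ with respect to $q$ in the direction $g$ is $\av{wg}$.
\item Outside of a discrete subset of $\Sigma$, the functions $\xi,p,\tilde p$ extend holomorphically in $(E,q)$ across $\Sigma$ from either side, with real boundary values of $\xi$. We call such points of $\Sigma$ regular. At regular points, and on the line $\Im E=\pi$, the function $\tilde p$ is a real multiple of $\bar p$.
\item Let $\beta\in\{\pi,2\pi\}$ and consider the self-adjoint operator $L^{\beta}:=D+e^{-i\beta}T-q$ on $L^2(\R)$. If $E\in\Omega$, $\Im E<\beta$, and $f,g\in L^2(\R)$ have compact supports, then
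\begin{equation}\label{eq_resolvent}
\int g\,(L_q-E)^{-1}f-\int e^{-\beta x}g\,(L^{\beta}+i\beta-E)^{-1}(e^{\beta x}f)=i\int g\psi\int f\varphi.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
We have $a(i\pi-z)=i\pi-(z+e^z)$. By the classical mapping properties of $z+e^z$, the function $a$ maps the strip $0<\Im k<2\pi$ conformally onto the complement of $[1,\infty)\cup([1,\infty)+2\pi i)$, preserving the sign of $\Im k-\pi$. This is (1) for $q=0$. By \eqref{eq_selfadjoint}, an exponent can lie on the line $\Im\xi=j\pi$ only if $\Im E=j\pi$. Hence (1) follows for $\Im E\notin\pi\Z$ by deforming $q$ to $0$, and for the remaining $E\in\Omega$ by continuity. Note that $\Omega$ is connected and $\xi$ is not constant. Claim (2) follows by differentiating $(L(\xi)-E)p=0$ and using \eqref{eq_normalization}.

For $0<\Im E<\pi$, the exponents in the strip $|\Im\xi|<\pi$ are $\xi(E)$ and $\overline{\xi(\bar E)}$. Thus this strip contains exactly two exponents $\xi_1,\xi_2$ whenever $|\Im E|<\pi$. The function $(e^{i\ell\xi_1}-e^{i\ell\xi_2})^2$ is holomorphic in $E$ and does not vanish for non-real $E$. Define the regular points of $\Sigma$ to be those where it does not vanish. At such a point, the pair $\{\xi_1,\xi_2\}$ is invariant under conjugation and has a real element. Both exponents are therefore real and simple, which gives the extension. The last assertion of (3) follows from \eqref{eq_selfadjoint} and \eqref{eq_normalization}.

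For (4), let $f_\zeta(x):=\sum_{m\in\Z}e^{-i\zeta(x+m\ell)}f(x+m\ell)$. The function
$$
\zeta\mapsto\frac{\ell^2}{2\pi}\av{g_{-\zeta}\,(L(\zeta)-E)^{-1}f_\zeta}
$$
is meromorphic and $\Gamma$-periodic. By the Bloch decomposition, its integrals over $[0,2\pi/\ell]$ and over $[0,2\pi/\ell]+i\beta$ are the two integrals on the left of \eqref{eq_resolvent}. The only pole between the two lines is $\xi$, with residue $(2\pi)^{-1}\int g\psi\int f\varphi$.
\end{proof}

\subsection{A bilinear identity}
Let $\psi_1,\varphi_2$ be Bloch solutions of $L_q\psi_1=E_1\psi_1$ and $L_q^t\varphi_2=E_2\varphi_2$, with exponents $\xi_1$ and $-\xi_2$. Assume that $\xi_1-\xi_2\notin\Gamma+2\pi i\Z$. Then
$$
\Theta:=(T-1)^{-1}(\psi_1\varphi_2)
$$
is a well-defined Bloch function. Comparing Fourier coefficients, we see that $T(\psi_1T^{-1}\varphi_2)=\varphi_2T\psi_1$. Multiply the equation for $\psi_1$ by $\varphi_2$ and the equation for $\varphi_2$ by $\psi_1$, and subtract. This gives $(T-1)(\psi_1T^{-1}\varphi_2)=(E_1-E_2-D)(\psi_1\varphi_2)$, so that
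\begin{equation}\label{eq_bilinear}
\psi_1T^{-1}\varphi_2=(E_1-E_2-D)\Theta,\qquad\varphi_2T\psi_1=(E_1-E_2-D)T\Theta.
\end{equation}

\begin{lem}\label{lemma_commute}
For all $E_1,E_2\in\Omega$, we have $\av{w(E_1)\,\partial_xw(E_2)}=0$.
\end{lem}

\begin{proof}
By continuity, we may assume that $\xi(E_1)\ne\xi(E_2)$. Write $w(E_j)=\psi_j\varphi_j$, and expand $\psi_1\varphi_2=\sum f_ke^{ikx}$, $\psi_2\varphi_1=\sum g_ke^{-ikx}$. Since $Dw(E_2)=\psi_2T^{-1}\varphi_2-\varphi_2T\psi_2$,
$$
\av{w(E_1)Dw(E_2)}=\av{(\psi_2\varphi_1)(\psi_1T^{-1}\varphi_2)}-\av{(\psi_1\varphi_2)(\varphi_1T\psi_2)}.
$$
By \eqref{eq_bilinear}, each of the two means on the right equals $\sum_kf_kg_k(E_1-E_2-k)/(e^{-k}-1)$.
\end{proof}

\subsection{The Darboux transformation}
\begin{lem}\label{lemma_darboux}
Let $0<\Im E<\pi$, let $\psi$ be as in Lemma $\ref{lemma_floquet}$, and put $\Theta:=(T-1)^{-1}|\psi|^2$. Then
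$$
q^E:=q+D\log(T\Theta/\Theta)
$$
is a well-defined real element of $H^1_\per$. It tends to $q$ in $H^1_\per$ as $E$ tends to a regular point of $\Sigma$. Along any smooth curve $z(\sigma)$ in the strip $0<\Im E<\pi$,
\begin{equation}\label{eq_darboux_ode}
\partial_\sigma q^{z(\sigma)}=-2\,\partial_x\Im\left(z'(\sigma)\,w\big(z(\sigma);q^{z(\sigma)}\big)\right).
\end{equation}
\end{lem}

\begin{proof}
We use \eqref{eq_bilinear} with $\psi_1=\psi$, $\varphi_2=\bar\psi$, $E_1=E$, $E_2=\bar E$. A Bloch function $g$ with $g,Tg\in H^1_{\rm loc}$ extends to a function which is continuous for $0\le\Im z\le1$ and holomorphic inside, and $Tg(x)=g(x+i)$. Thus $T$ respects products of such functions, and also quotients whose denominators have no zeros in the closed strip.

{\it Step 1: $\Theta$ has no zeros in the closed strip.} The frequencies $k$ of $|\psi|^2$ satisfy $0<\Im k<2\pi$. For $0<\Im z<1$, we have
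$$
\Theta(z)=i\int_\R\frac{|\psi(y)|^2\,dy}{1-e^{2\pi(z-y)}};
$$
for a single exponential $e^{iky}$, this reduces to $\int_0^\infty t^{s-1}(1+t)^{-1}dt=\pi/\sin\pi s$. Hence $\Re\Theta<0$ for $0<\Im z<1/2$, $\Re\Theta>0$ for $1/2<\Im z<1$, and $\Im\Theta>0$ for $\Im z=1/2$. On the real line, the definition of $\Theta$ gives $T\Theta=-\bar\Theta$, and so $2\Re\Theta=-|\psi|^2$. If $\Theta(x_0)=0$, then $\psi(x_0)=0$, and $\Theta'(x_0)=0$ by \eqref{eq_bilinear}. Since $\Theta,T\Theta\in H^2_{\rm loc}$, the function $\Theta$ is $C^1$ up to the boundary, and this contradicts the Hopf lemma for $\Re\Theta$.

It follows that $\log\Theta(z)$ is the sum of $i\kappa z$ and a periodic holomorphic function, where $\kappa\in\xi-\bar\xi+\Gamma$. The function $\Phi:=\log\Theta(x+i)-\log\Theta(x)$ belongs to $H^2_\per$, is purely imaginary, and has mean $-\kappa$. In particular, $q^E=q+D\Phi$ is real.

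If $E$ tends to a regular point, then $\kappa_0:=2i\Im\xi\to0$, and $(e^{-\kappa_0}-1)e^{-i\kappa_0x}\Theta$ tends in $H^2_\per$ to the positive constant $\av{|p|^2}$. Therefore $q^E-q=-2\partial_x\arg\Theta\to0$ in $H^1_\per$.

{\it Step 2: Bloch solutions for $q^E$.} By \eqref{eq_bilinear},
\begin{equation}\label{eq_difference}
q^E-q=\frac{\psi T^{-1}\bar\psi}{\Theta}-\frac{\bar\psi T\psi}{T\Theta}.
\end{equation}
Let $\phi:=\psi/\Theta$. Using $T\Theta-\Theta=|\psi|^2$, \eqref{eq_bilinear}, and \eqref{eq_difference}, we obtain
$$
(L_q-\bar E)\phi=\phi\left(E-\bar E-\frac{D\Theta}{\Theta}-\frac{\bar\psi T\psi}{T\Theta}\right)=(q^E-q)\phi.
$$
Thus $L_{q^E}\phi=\bar E\phi$. By conjugation, $\bar\psi/T\Theta=-\bar\phi$ solves the transposed equation for $q^E$ at the energy $E$, with exponent $-\xi(E;q)$.

For $z$ close to $E$, let $\psi_z$ be the solution from Lemma \ref{lemma_floquet} for $q$ at the energy $z$, holomorphic in $z$, with $\psi_E=\psi$. Put $\Theta_z:=(T-1)^{-1}(\psi_z\bar\psi)$ and $y_z:=\psi_z-\phi\Theta_z$. Then
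\begin{align*}
(L_{q^E}-z)(\phi\Theta_z)&=\phi\,(D+\bar E-z)\Theta_z+T\phi\,(T\Theta_z-\Theta_z)\\
&=\psi_z\left(-\phi T^{-1}\bar\psi+\bar\psi T\phi\right)=(q-q^E)\psi_z=(L_{q^E}-z)\psi_z.
\end{align*}
Hence $L_{q^E}y_z=zy_z$, and $y_z$ has exponent $\xi(z;q)$. Denote $\partial_z|_{z=E}$ by a dot. Since $y_E=0$, the function $\dot y=\dot\psi-\phi\dot\Theta$ is a Bloch solution for $q^E$ at the energy $E$, with exponent $\xi(E;q)$.

{\it Step 3: the differential equation.} The Wirtinger derivative of $\Phi$ is
$$
\partial_E\Phi=\frac{\dot\Theta+\dot\psi\bar\psi}{T\Theta}-\frac{\dot\Theta}{\Theta}=\dot y\,\frac{\bar\psi}{T\Theta}.
$$
By Step 2 and Lemma \ref{lemma_floquet}(1), it is a constant multiple of $w(E;q^E)$. By Step 1, its mean is $-\partial_E\xi(E;q)$. Suppose that this number is not zero. Then $\dot y\ne0$, so that $y_z\ne0$ for $z\ne E$ close to $E$, and $\xi(z;q^E)=\xi(z;q)$ for these $z$. Lemma \ref{lemma_floquet}(2) now gives $\av{w(E;q^E)}=\partial_E\xi(E;q)$, and therefore $\partial_E\Phi=-w(E;q^E)$. By continuity, this holds for all $E$. As $\Phi$ is purely imaginary, $\partial_\sigma\Phi=2i\Im(z'\partial_E\Phi)$. Applying $D$ gives \eqref{eq_darboux_ode}.
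\end{proof}

\section{Invariant tori and the proof of Theorem \ref{th_periodic}}
\subsection{Estimates in terms of the spectrum}
The constants in this subsection and the next do not depend on $\ell$.

\begin{lem}\label{lemma_holder}
Suppose that $q\in H^1_\per$ and $\Sigma=\spec L_q$ is homogeneous. Then, for any intervals $J,J'$ of unit length and any non-real $E$,
$$
\|\mathbf 1_J(L_q-E)^{-1}\mathbf 1_{J'}\|\le C|\Im E|^{\alpha-1},
$$
where $C$ is an absolute constant.
\end{lem}

\begin{proof}
Let $f$ be a unit vector supported in a unit interval, and let $m_f$ be its spectral measure. Put
$$
H(E):=ie^\pi+\int\frac{dm_f(t)}{t-E},\qquad\Im E>0.
$$
Apply \eqref{eq_resolvent} with $\beta=\pi$ and $g=\bar f$. At regular points of $\Sigma$, the right hand side is purely imaginary by Lemma \ref{lemma_floquet}(3), and the second term on the left is at most $e^\pi/\pi$ in absolute value. Hence $|\Re H|\le\Im H$ at these points. Thus $\arg H-\pi/2$ is the Poisson integral of a function bounded by $\pi/2$ on $\R$ and by $\pi/4$ on $\Sigma$. By the Cauchy--Riemann equations,
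$$
\big|y\,\partial_y\log|H(E+iy)|\big|\le1-\frac\pi4\int_\Sigma\frac{2y^2|t-E|\,dt}{\pi((t-E)^2+y^2)^2},\qquad E\in\R,\ y>0,
$$
since the same integral over $\R$ equals $2/\pi$. Let $E\in\Sigma$. By \eqref{eq_homogeneous}, the set $\Sigma\cap\{y/8<|t-E|<y\}$ has measure at least $y/4$, and the integrand is at least $1/(16\pi y)$ on it. The right hand side is therefore at most $1-\alpha$. It follows that $|H(E+iy)|\le Cy^{\alpha-1}$ for $E\in\Sigma$ and $y\le1$. Consequently, $m_f(I)\le C|I|^\alpha$ for all intervals $I$, and $\int|t-E|^{-1}dm_f(t)\le C|\Im E|^{\alpha-1}$ for all non-real $E$. The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{lem}\label{lemma_w}
Under the same assumptions, let $s\ge1$, $q\in H^s_\per$, and $0<\Im E\le1$. Then
$$
\|\partial_xw(E;q)\|_s\le C_sA_s(q)(1+|E|)^{2s+1}(\Im E)^{\alpha-1},
$$
where $A_s(q):=(1+\|q\|_s)\prod_{j=0}^{s-1}(1+\|q\|_j)^2$.
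\end{lem}

\begin{proof}
By \eqref{eq_resolvent} with $\beta=\pi$ and Lemma \ref{lemma_holder},
\begin{equation}\label{eq_product}
\|\psi\|_{L^2(m,m+1)}\|\varphi\|_{L^2(n,n+1)}\le C(\Im E)^{\alpha-1}+Ce^{\pi(n-m)},\qquad m,n\in\Z.
\end{equation}
Since $4>\pi$, the function $a(k)-4i$ has no zeros for $0\le\Im k\le\pi$. Fix $\delta>0$ such that $|a(k)-4i|\ge c(1+|k|)$ for $-\delta\le\Im k\le\pi+\delta$, and let
$$
\varpi(x):=\left(e^{\delta x}+e^{-(\pi+\delta)x}\right)^{-1}.
$$
Summation of \eqref{eq_product} gives $\|\varpi\psi\|_{L^2(\R)}\|\varpi\,\varphi(-\,\cdot)\|_{L^2(\R)}\le C(\Im E)^{\alpha-1}$.

The convolution operator $(a(D)-4i)^{-1}$ is bounded from $H^j$ to $H^{j+1}$ with each of the weights $e^{-\delta x}$ and $e^{(\pi+\delta)x}$. Splitting a function into two pieces supported on half-lines, we obtain the same bound with the weight $\varpi$. Since $\psi=(a(D)-4i)^{-1}(q+E-4i)\psi$, we have
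$$
\|\varpi\psi\|_{H^{j+1}(\R)}\le C_j(1+|E|+\|q\|_j)\|\varpi\psi\|_{H^j(\R)},\qquad0\le j\le s.
$$
The same holds for $\varphi(-x)$, which is a Bloch solution for the potential $q(-x)$. It remains to use the inequality $\|\psi\varphi\|_{H^{s+1}}\le C_s(\|\psi\|_{H^{s+1}}\|\varphi\|_{H^s}+\|\psi\|_{H^s}\|\varphi\|_{H^{s+1}})$ on $(0,1)$, and to apply the result to all translates of $q$.
\end{proof}

\subsection{The flows associated with the gaps}
Let $q_0$ be as in Theorem \ref{th_periodic}, and define
$$
\cM:=\{q\in H^1_\per\text{ real}\colon\av q=0,\ \xi(E;q)=\xi(E;q_0)\text{ whenever }\Im E\notin\{0,2\pi\}\}.
$$
This set is closed. At a real energy $E$, the two exponents with $|\Im\xi|<\pi$ are $\xi(E+i0)$ and $\overline{\xi(E-i0)}$. Hence all elements of $\cM$ have the same spectrum $\Sigma$ and the same regular points. The components of $\Sigma$ will be called {\it bands}. They are non-degenerate intervals, and only finitely many of them meet any bounded set.

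We may assume that $|G|\le1$ for all $G\in\cG$. For each gap $G$, choose regular points in the two adjacent bands, within distance $|G|$ of $G$. Join them from left to right by a path $z_G(\sigma)$, $0\le\sigma\le1$, which consists of two vertical segments and a horizontal segment at height $|G|$. Define
$$
Y_G^\sigma(q):=-2\,\partial_x\Im\big(z_G'(\sigma)\,w(z_G(\sigma);q)\big),\qquad X_G^\sigma:=\int_0^\sigma Y_G^{\sigma'}d\sigma',\qquad X_G:=X_G^1.
$$
By Lemma \ref{lemma_floquet}, these are real analytic vector fields in an $H^s_\per$-neighborhood of $\cM\cap H^s_\per$, for each $s\ge1$. They are Hamiltonian with respect to the bracket $\av{\nabla F_1\,\partial_x\nabla F_2}$, because $w$ is the gradient of $\xi$. By Lemma \ref{lemma_commute}, they all commute, and their flows preserve $\cM$. Lemma \ref{lemma_w} gives
\begin{equation}\label{eq_X_bound}
\|X_G^\sigma(q)\|_s\le C_sA_s(q)E_G^{2s+1}|G|^\alpha,\qquad q\in\cM\cap H^s_\per.
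\end{equation}

\begin{prop}\label{prop_torus}
If $c_*$ is small enough, there exists a map $U\colon(\R/\Z)^\cG\to\cM$, continuous with values in every $H^s_\per$, such that $U(0)=q_0$ and
$$
\partial_{\theta_G}U=X_G(U),\qquad\|X_G(U)\|_s\le C_sE_G^{2s+1}|G|^\alpha,\qquad\|U\|_s\le C_sS_s.
$$
Here $C_s$ depends only on $s$ and on an upper bound for $S_s$.
\end{prop}

\begin{proof}
By \eqref{eq_X_bound}, we have $\|X_G^\sigma(q)\|_1\le C E_G^3|G|^\alpha$ for $q\in\cM$ with $\|q\|_1\le1$. Choose $c_*$ so that $\|q_0\|_1+C\sum_GE_G^3|G|^\alpha\le1/4$. If $q\in\cM$ and $\|q\|_1\le1/2$, then the flow of $X_G^\sigma$ starting at $q$ exists up to time one. Let $q(\sigma)$ be its value at time one. Since $X_G^\sigma$ commutes with $\partial_\sigma X_G^\sigma=Y_G^\sigma$, we have
$$
\partial_\sigma q(\sigma)=Y_G^\sigma(q(\sigma)),\qquad q(0)=q.
$$
By Lemma \ref{lemma_darboux}, the curve $q^{z_G(\sigma)}$ solves the same initial value problem. The two curves coincide, and letting $\sigma\to1$ gives $q(1)=q$. In other words, the flow of $X_G$ has period one.

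Suppose that $\theta$ has finitely many non-zero coordinates $\theta_G\in[0,1]$. Define $U(\theta)$ by applying to $q_0$ the flows of the fields $X_G$ for the times $\theta_G$. By the choice of $c_*$, all trajectories stay in the ball $\|q\|_1\le1/4$. The result does not depend on the order of the flows, and is periodic in each coordinate. The factor $A_s(q)$ is affine in $\|q\|_s$. Therefore \eqref{eq_X_bound}, Gronwall's inequality, and induction on $s$ show that $U(\theta)\in H^s_\per$ and give the stated bounds. These bounds are summable over $G$, so that $U$ extends continuously to $(\R/\Z)^\cG$ with the same properties.
\end{proof}

\subsection{The ILW vector field}
In this subsection, constants may depend on $\ell$ and $q_0$. Let $\cK$ be the range of $U$. It is connected, and compact in every $H^s_\per$. Let $\cV$ be the closed real linear span of the fields $X_G$ in the Banach space $C(\cK;C(\R/\ell\Z))$. For $\Im E=\pi$, Lemma \ref{lemma_floquet} gives
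$$
\rho(E;q):=\frac{|p|^2}{\av{|p|^2}}=\frac{w(E;q)}{\partial_E\xi}.
$$

\begin{lem}\label{lemma_span}
If $\Im E=\Im E'=\pi$, then the field $q\mapsto\partial_x\rho(E;q)-\partial_x\rho(E';q)$ belongs to $\cV$.
\end{lem}

\begin{proof}
Fix $q\in\cK$ and a real continuous periodic function $g$, and let $w_g(z):=\av{g\,w(z;q)}$. By \eqref{eq_resolvent} with $\beta=2\pi$ and Lemma \ref{lemma_holder},
\begin{equation}\label{eq_wg}
|w_g(z)|\le C|\Im z|^{\alpha-1}\ \text{ for }-1\le\Im z\le\pi,\qquad|w_g(z)|\le C|\Im z|^{-1}\ \text{ for }\Im z\le-1.
\end{equation}
Define $W(z):=\Im\int_{i\pi}^zw_g$ for $0<\Im z\le\pi$, and continue it to the lower half-plane through $(-\infty,\min\Sigma)$. It vanishes on the line $\Im z=\pi$, where $w_g$ is real. By \eqref{eq_wg}, it has continuous boundary values on $\R$ from both sides. Both boundary values are constant on each band, because $w_g$ is real at regular points, and they have the same derivative in each gap. Hence they coincide. Thus $W$ is continuous for $\Im z\le\pi$ and harmonic in $\Omega_-:=\{\Im z<\pi\}\setminus\Sigma$. By \eqref{eq_wg}, it is bounded for $\Im z\ge-1$ and grows at most logarithmically below this line. By the Phragm\'en--Lindel\"of principle, it is bounded.

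Number the bands from left to right. Let $W_j$ be the value of $W$ on the $j$th band, and let $\mathfrak h_j$ be the harmonic measure of this band in $\Omega_-$. Then $W=\sum_jW_j\mathfrak h_j$. Taking the normal derivative on the line $\Im z=\pi$, we obtain
$$
w_g(E)=-\sum_jW_j|\nabla\mathfrak h_j(E)|.
$$
For $g=1$, we have $W=\Im\xi-\pi$ and $W_j=-\pi$, so that $\partial_E\xi=\pi\sum_j|\nabla\mathfrak h_j(E)|$. Consequently,
$$
\av{g\,\rho(E;q)}=-\pi^{-1}\sum_jW_j\,t_j(E),\qquad t_j(E)\ge0,\quad\sum_jt_j(E)=1,
$$
where the weights $t_j(E)$ depend only on $\Sigma$ and $E$. If $G$ is the gap following the $j$th band, then $W_{j+1}-W_j=\Im\int_{z_G}w_g$. Summation by parts gives
$$
\av{g\,(\rho(E;q)-\rho(E';q))}=\sum_Gc_G\Im\int_{z_G}w_g,\qquad|c_G|\le1,
$$
with $c_G$ independent of $g$ and $q$. Taking $g$ to be the derivative of a test function, we see that the field in question equals $-\frac12\sum_Gc_GX_G$. The series converges uniformly on $\cK$ by Proposition \ref{prop_torus}.
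\end{proof}

\begin{lem}\label{lemma_ilw_field}
The fields $q\mapsto\partial_xq$ and $q\mapsto\partial_x(\Lambda q-q^2)$ belong to $\cV$.
\end{lem}

\begin{proof}
For large $M$, let $\xi_M:=i\pi-\log M$. Then
$$
L(\xi_M)=\xi_M-M+d_M(D)-q,\qquad d_M(k):=k+M(1-e^{-k}).
$$
Put $B(k):=(1-e^{-k})^{-1}=\frac12(1+\coth\frac k2)$ for $k\in\Gamma\setminus\{0\}$, and $B(0):=0$. The function $B$ is bounded on $\Gamma$ and $kB(k)\ge0$. Hence, on $\Gamma\setminus\{0\}$,
$$
|d_M^{-1}|\le C/M,\qquad d_M^{-1}=M^{-1}B-M^{-2}kB^2+O(M^{-3}k^2).
$$
We look for an eigenfunction $1+y$ of $d_M(D)-q$ with $\av y=0$. Since $\av q=0$, the equations are $\lambda=-\av{qy}$ for the eigenvalue and $y=d_M(D)^{-1}(q+qy+\lambda y)$, where the zero mode is omitted. The contraction principle gives a solution with
$$
y=M^{-1}B(D)q+M^{-2}\left(B(D)(qB(D)q)-DB(D)^2q\right)+O(M^{-3})
$$
in $H^2_\per$, uniformly on $\cK$. The number $\lambda$ is real. Thus $E_M:=\xi_M-M+\lambda$ has imaginary part $\pi$, and $\xi(E_M;q)=\xi_M$. The number $E_M$ depends continuously on $q\in\cK$ and belongs to the discrete set $\{E\colon\xi(E;q_0)=\xi_M\}$. It is therefore independent of $q$.

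Let us expand $|1+y|^2=1+y+\bar y+|y|^2$. We have $B(k)+B(-k)=1$ and $k(B(k)^2-B(-k)^2)=k\coth\frac k2$, so that the terms linear in $q$ are $M^{-1}q-M^{-2}\Lambda q$. For $j+k\ne0$, the coefficient of $M^{-2}\hat q(j)\hat q(k)e^{i(j+k)x}$ is
$$
B(j+k)B(k)+B(-j-k)B(-k)+B(j)B(-k).
$$
With $c_k:=\coth\frac k2$, its symmetrization in $j,k$ is $\frac12+\frac14c_{j+k}(c_j+c_k)+\frac14(1-c_jc_k)$. By the addition formula for $\coth$, this equals $1$. Since $\av{|1+y|^2}=1+O(M^{-2})$, we arrive at
$$
\partial_x\rho(E_M;q)=M^{-1}\partial_xq-M^{-2}\partial_x(\Lambda q-q^2)+O(M^{-3}),
$$
uniformly in $x$ and $q\in\cK$. Take $E=E_M$ and $E'=E_{M'}$ in Lemma \ref{lemma_span}, and let $M'\to\infty$. It follows that $\partial_x\rho(E_M;\cdot)\in\cV$. As $\cV$ is a closed subspace, it contains both coefficients of the expansion.
\end{proof}

\subsection{Proof of Theorem \ref{th_periodic}}
Let $Y\in\cV$ be the limit of finite sums $Y_m=\sum_Gc^{(m)}_GX_G$. Fix a free ultrafilter on $\mathbb N$, and let $\chi_Y(t)$ be the limit of $tc^{(m)}$ along it in the compact group $(\R/\Z)^\cG$. Then $\chi_Y$ is a homomorphism; we will not need its continuity. For each $\theta$, the curves $t\mapsto U(\theta+tc^{(m)})$ are integral curves of $Y_m$. They are uniformly Lipschitz with values in $C(\R/\ell\Z)$, and therefore converge along the ultrafilter locally uniformly in $t$. Passing to the limit in the integral equation, we see that $t\mapsto U(\theta+\chi_Y(t))$ is an integral curve of $Y$.

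By Lemma \ref{lemma_ilw_field}, this applies to the fields $\partial_x(\Lambda q-2q-q^2)$ and $\partial_xq$. Let $\chi_1$ and $\chi_2$ be the corresponding homomorphisms. Then $u(t,\cdot):=U(\chi_1(t))$ is a regular solution of \eqref{eq_ilw2}, and $U(\theta+\chi_2(x))$ is the translate of $U(\theta)$ by $x$. Let $f(\theta)$ be the value of the function $U(\theta)$ at the origin. Then $u(t,x)=f(\chi_1(t)+\chi_2(x))$, and the required estimates follow from Proposition \ref{prop_torus}.\qed

\section{Spectral estimates for periodic approximations}
\subsection{The setting and the main estimate}
For $\ell\in\mathbb N$, choose $\omega^\ell\in\Gamma^d$ with $\max_j|\omega^\ell_j-\omega_j|\le\pi/\ell$. On the group $\Gamma_0:=\{n\cdot\omega^\ell\colon n\in\Z^d\}\subset\Gamma$, define
$$
|k|_*:=\min\{|n|^\mu\colon n\cdot\omega^\ell=k\}.
$$
This function is even and subadditive. In this section, constants depend on $\omega,r,\mu$, but not on $\ell$, $\ep$, or the energy. If $k=n\cdot\omega^\ell\ne0$, then \eqref{eq_dioph} gives
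$$
|k|\ge\max\{2\pi/\ell,\ \gamma|n|^{-\tau}-\pi|n|/\ell\}\ge\tfrac12\gamma|n|^{-\tau-1}.
$$
Hence, with $\nu:=\max\{\tau+1,d\}/\mu$,
\begin{equation}\label{eq_group}
c|k|_*^{-\nu}\le|k|\le C|k|_*^\nu\quad(k\ne0),\qquad\#\{k\colon|k|_*\le K\}\le CK^\nu\quad(K\ge1).
\end{equation}
For scalar or matrix functions $g=\sum_{k\in\Gamma_0}g_ke^{ikx}$, we use the submultiplicative norms $|g|_\rho:=\sum_ke^{\rho|k|_*}|g_k|$. The function
$$
q_\ell(x):=Q(\omega^\ell x)-\av{Q(\omega^\ell\,\cdot)}
$$
is $\ell$-periodic and satisfies $|q_\ell|_r\le\ep$.

Let $q=q_\ell$, and consider the counting function
$$
N(E):=\int_0^{2\pi/\ell}\#\{\text{eigenvalues of }L(\xi)\text{ below }E\}\,d\xi,
$$
which is $2\pi$ times the integrated density of states. On a component $G$ of $\R\setminus\Sigma$, the integrand is constant in $\xi$ and $E$. We call the value $k_G$ of $N$ on $G$ the {\it label} of $G$. Different components have different labels, and the half-line $(-\infty,\min\Sigma)$ has label $0$. Comparison with $a(D)$ shows that, for $\ep\le1$,
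\begin{equation}\label{eq_crude}
\Sigma\subset[1-\ep,\infty),\qquad|G|\le2\ep\quad(G\in\cG),\qquad N(E)\ge E-2.
\end{equation}

\begin{thm}\label{th_spectrum}
If $\ep$ is small enough, then for every $\ell$ the spectrum $\Sigma$ of $L_{q_\ell}$ has the following properties.
\begin{itemize}
\item[(sp1)] For every gap $G$, we have $k_G\in\Gamma_0$, $E_G\le C|k_G|_*^\nu$, and $|G|\le C\exp(-c|k_G|_*^{1/9})$.
\item[(sp2)] $\Sigma$ is homogeneous.
\end{itemize}
\end{thm}

\subsection{Hill operators}
For an $\ell$-periodic second order operator $P$, define $N_P$ in the same way as $N$.

\begin{lem}\label{lemma_hill}
There exists $\eta_0>0$ with the following property. Let $\lambda\ge-1$, $\varkappa:=(2+\lambda)^{1/2}$, and $P=D^2+V-\lambda$, where $V$ is real and $|V|_{r/2}\le\eta_0\varkappa$. Let $0<\delta\le1/2$. Then
\begin{enumerate}
\item $N_P(\delta)-N_P(-\delta)\le C\delta^{1/3}$.
\item If $\dist(0,\spec P)\ge\delta$, then $N_P(0)\in\Gamma_0$ and $|N_P(0)|_*\le C\log^9(\varkappa/\delta)$.
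\end{enumerate}
\end{lem}

\begin{proof}
In the variables $y=(g,g'/\varkappa)$, the equation $Pg=0$ becomes $y'=(A_0+F_0)y$, where
$$
A_0=\begin{pmatrix}0&\varkappa\\-\lambda/\varkappa&0\end{pmatrix},\qquad|F_0|_{r/2}\le\eta_0.\qquad\text{Let also}\quad J:=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
$$
Orient the plane so that $y'=Jy$ has rotation number $1$. Then $N_P(t)$ is twice the rotation number of the system corresponding to $Pg=tg$, see \cite{JM}. Put
$$
\eta_j:=\eta_0^{(3/2)^j},\qquad r_j:=20^{-j}r/2,\qquad K_j:=2r_j^{-1}\log(1/\eta_j)\le C\log^9(1/\eta_j).
$$
We will construct substitutions $y=B_j(x)z$, with $B_j(x)\in SL(2,\R)$, which transform the system into $z'=(A_j+F_j)z$ with constant $A_j$, so that the following hold.
\begin{itemize}
\item[(kam1)] $|F_j|_{r_j}\le\eta_j$, and the symmetric part of $A_j$ has norm at most $2$.
\item[(kam2)] $\sup_x\|B_j(x)\|^2\le\eta_j^{-1/100}$.
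\item[(kam3)] The substitution decreases rotation numbers by $m_j/2$, where $m_j\in\Gamma_0$ and $|m_j|_*\le K_j$.
\end{itemize}
Let us describe one step, omitting the index $j$. Suppose that a small traceless $Y$ solves $Y'-[A,Y]=Z$. The substitution $e^Y$ replaces $A+F$ by
\begin{equation}\label{eq_kam_step}
A+e^{-Y}Fe^Y-\int_0^1e^{-tY}Ze^{tY}dt=A+F-Z+O\big(|Y|(|F|+|Z|)\big).
\end{equation}
The modes of $F$ with $|k|_*>K$ have total norm at most $\eta^2$ at the radius $r_j/2$. By \eqref{eq_group}, if $\eta_0$ is small, then distinct frequencies with $|k|_*\le K$ are at distance at least $cK^{-\nu}\gg\eta^{1/20}$. Let $\pm i\vartheta$ be the eigenvalues of $A$.

Suppose first that $|k-2\vartheta|\ge\eta^{1/20}$ for all $0<|k|_*\le K$. By (kam1), the off-diagonal entry of the Schur form of $A$ is bounded. Hence $\|(ik-\operatorname{ad}A)^{-1}\|\le C\eta^{-3/20}$ for these $k$. Let $Z$ be the sum of the corresponding modes of $F$. Then \eqref{eq_kam_step} gives $A_{j+1}=A+\av F$, with an error $O(\eta^{37/20})$.

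Otherwise, there is a unique $k_0$ with $0<|k_0|_*\le K$ and $|k_0-2\vartheta|<\eta^{1/20}$. In this case $\vartheta$ is real and $|\vartheta|\ge cK^{-\nu}$. After a constant substitution $S$ with $\|S\|^2=\|A\|/|\vartheta|\le CK^\nu$, and a choice of the sign of $\vartheta$, we may assume that $A=\vartheta J$. Now $\operatorname{ad}A$ is diagonal, with eigenvalues $0,\pm2i\vartheta$. Let $Z$ consist of all components of the modes $|k|_*\le K$ whose divisors are at least $\eta^{1/20}$ in absolute value. What remains of these modes is a constant multiple of $J$ and the two resonant components at $\pm k_0$. They become constant after the substitution $e^{k_0xJ/2}$, which also replaces $A$ by $(\vartheta-k_0/2)J$. Thus $\|A_{j+1}\|\le1$. At the radius $r_{j+1}$, the last substitution multiplies the error by at most $Ce^{r_{j+1}K}=C\eta^{-1/10}$. The new error is therefore at most $CK^{2\nu}\eta^{35/20}\le\eta^{3/2}$.

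This proves (kam1). Each step multiplies $\|B_j\|^2$ by at most $CK_j^\nu$, and adds $0$ or $k_0$ to $m_j$. This gives (kam2) and (kam3) for small $\eta_0$.

For a perturbation of $z'=A_jz$ of supremum norm $\eta\le1$, the angle of $z$ satisfies
\begin{equation}\label{eq_prufer}
\theta'=c_0+c_1\cos(2\theta+c_2)+O(\eta),\qquad0\le c_1\le2,\quad\det A_j=c_0^2-c_1^2.
\end{equation}
Without the error term, the rotation number is $\sgn(c_0)(c_0^2-c_1^2)_+^{1/2}$. By comparison, the perturbation changes it by $O(\eta^{1/2})$. To prove (1), take the smallest $j$ with $\eta_j\le\delta$. The substitution $B_j$ turns the systems for $Pg=\pm\delta g$ into perturbations of $A_j$ of size at most $\eta_j+\delta\eta_j^{-1/100}\le C\delta^{2/3}$, and (1) follows.

In the setting of (2), we have $\|Dg\|^2\le\|Pg\|\|g\|+C\varkappa^2\|g\|^2$ on every Bloch fibre with a real exponent, so that $\|DP^{-1}\|\le C\varkappa/\delta$. Therefore $P+2itD-t^2$ is invertible on these fibres for $|t|\le c\delta/\varkappa$. This means that the Lyapunov exponent of the system is at least $c\delta/\varkappa$. On the other hand, it is at most $|\Im\vartheta|+C\eta_j^{1/2}$, as one sees by conjugating the Schur form of $A_j$ with $\operatorname{diag}(1,\eta_j^{1/2})$. Take the smallest $j$ with $\eta_j\le c'(\delta/\varkappa)^2$, where $c'$ is small. Then $c_1^2-c_0^2\ge c(\delta/\varkappa)^2$, and $c_1-|c_0|$ exceeds the error in \eqref{eq_prufer}. The angle $\theta$ is then bounded. Hence $N_P(0)=m_j$, and (2) follows from (kam3).
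\end{proof}

\subsection{Reduction to a Hill operator at a fixed energy}
For real $E$, the equation $a(\zeta)=E$ has two roots $\zeta_\pm$ in the strip $|\Im\zeta|<\pi$, counted with multiplicity. For $E\ge1$, they are real, with $-E\le\zeta_-\le0$ and $E-1\le\zeta_+\le E$. For $E<1$, they are complex conjugate. Fix $E_*\in(1/2,1)$ such that $|\Im\zeta_\pm|\le1/2$ for $E\ge E_*$.

\begin{lem}\label{lemma_reduction}
If $\ep$ is small enough, then for every $E\ge E_*$ there exists an operator $P$ satisfying the assumptions of Lemma $\ref{lemma_hill}$, with $\varkappa\le CE$, such that $N_P(0)=N(E)$ and, for $0<\delta\le c$,
\begin{gather}
N_P(-C\delta E^2)\le N(E-\delta)\le N(E+\delta)\le N_P(C\delta E^2),\label{eq_counting}\\
\dist(E,\Sigma)\ge\delta\quad\Longrightarrow\quad\dist(0,\spec P)\ge c\delta/E.\label{eq_gap_transfer}
\end{gather}
\end{lem}

\begin{proof}
{\it Step 1: the free symbol.} Let
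$$
P_0(\zeta):=(\zeta-\zeta_+)(\zeta-\zeta_-),\qquad b(\zeta):=\left(\frac{P_0(\zeta)}{a(\zeta)-E}\right)^{1/2},\qquad v(\zeta):=|\zeta|+E.
$$
The function $b$ is holomorphic for $|\Im\zeta|<\pi$ and positive on $\R$. We claim that
\begin{equation}\label{eq_symbols}
|P_0|\ge cv\ \text{ for }|\Im\zeta|=1,\qquad|b|^2\le Cv\ \text{ for }|\Im\zeta|\le1,\qquad b^{-2}\le C(a+E)\ \text{ on }\R.
\end{equation}
On the lines $|\Im\zeta|=1$, both factors of $P_0$ are at least $1/2$ in absolute value, and the larger one is at least $cv$. This gives the first bound. On the same lines, $|a(\zeta)-E|\ge c(1+|\zeta-E|)$. Indeed, for $E\le3$ this follows from the absence of zeros and the growth of $a$. For $E\ge3$ and $\Re\zeta\ge1$, use $|e^{-\zeta}|\le\frac12|\zeta-E|$. For $E\ge3$ and $\zeta=t+i$ with $t\le1$, use $\Im(e^i(a(\zeta)-E))=(t-E)\sin1+\cos1$; the line $\Im\zeta=-1$ is symmetric. The second bound follows on the two lines. It extends to the strip by the maximum principle, since $v$ is comparable to $|\zeta+i(E+2)|$ there. For the third bound, apply the maximum principle to $b^{-2}$ on a disc of radius between $1/4$ and $1$, whose boundary is at distance at least $c$ from $\zeta_\pm$.

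{\it Step 2: division.} Consider operators $S=\sum_{k\in\Gamma_0}e^{ikx}s_k(D)$, where the $s_k$ are holomorphic for $|\Im\zeta|<1$ and continuous up to the boundary. Let
$$
[S]_\rho:=\sum_ke^{\rho|k|_*}\sup|s_k|,\qquad[S]'_\rho:=\sum_ke^{\rho|k|_*}\sup|s_k/v|,
$$
with suprema over the strip. We have $s(D)e^{ikx}=e^{ikx}s(D+k)$ and $v(\zeta+k)\le(1+2|k|)v(\zeta)$. Hence $[\,\cdot\,]_\rho$ is submultiplicative and invariant under taking adjoints, and \eqref{eq_group} gives, for $0<t<\rho\le r$,
\begin{equation}\label{eq_calculus}
[ZS]'_\rho\le[Z]_\rho[S]'_\rho,\qquad[SZ]'_{\rho-t}\le Ct^{-\nu}[S]'_\rho[Z]_\rho,\qquad[S^*]'_{\rho-t}\le Ct^{-\nu}[S]'_\rho.
\end{equation}
Suppose that $|s|\le v$, and let $l$ be the linear polynomial interpolating $s$ at $\zeta_\pm$. Its slope is bounded: use Cauchy's formula for $E\le3$, and $\zeta_+-\zeta_-\ge E-1$ for $E\ge3$. Hence $|l|\le Cv$. By \eqref{eq_symbols} and the maximum principle, $|(s-l)/P_0|\le C$. Applying this to each $s_k$, we obtain a linear decomposition
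\begin{equation}\label{eq_division}
S=ZP_0(D)+W,\qquad[Z]_\rho+[W]'_\rho\le C[S]'_\rho,
\end{equation}
where $W$ is a differential operator of order at most one. By a Neumann series and the first bound in \eqref{eq_calculus}, the same holds with $P_0(D)$ replaced by any operator which is sufficiently close to it in the norm $[\,\cdot\,]'_\rho$.

{\it Step 3: the iteration.} We have
$$
b(D)(L_q-E)b(D)=P_0(D)+S_0,\qquad S_0:=-b(D)\,q\,b(D),\qquad[S_0]'_{3r/4}\le C\ep.
$$
Let $\rho_j:=r/2+2^{-j}r/4$. Given symmetric operators $P_j$ and $S_j$, starting from $P_0=P_0(D)$, write $S_j/2=Z_jP_j+W_j$ as in \eqref{eq_division}. Then
$$
(1-Z_j)(P_j+S_j)(1-Z_j)^*=P_{j+1}+S_{j+1},
$$
where
$$
P_{j+1}:=P_j+W_j+W_j^*,\qquad S_{j+1}:=(S_j/2-W_j)Z_j^*-Z_jS_j-S_jZ_j^*+Z_jS_jZ_j^*.
$$
By \eqref{eq_calculus}, $[S_{j+1}]'_{\rho_{j+1}}\le C2^{\nu j}([S_j]'_{\rho_j})^2$ and $[P_{j+1}-P_j]'_{\rho_{j+1}}\le C2^{\nu j}[S_j]'_{\rho_j}$. For small $\ep$, the iteration therefore continues indefinitely and converges. In the limit,
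\begin{equation}\label{eq_congruence}
A\,b(D)(L_q-E)b(D)A^*=P:=P_0(D)+W,\qquad[A-1]_{r/2}+[W]'_{r/2}\le C\ep,
\end{equation}
where $W$ is a symmetric differential operator of order at most one. Thus $W=g_1D+Dg_1+g_0$ with real $g_0,g_1$ satisfying $|g_1|_{r/2}\le C\ep$ and $|g_0|_{r/2}\le C\ep E$. With $\zeta_0:=(\zeta_++\zeta_-)/2$ and $\lambda:=(\zeta_+-\zeta_-)^2/4$, we have
$$
P=(D-\zeta_0+g_1)^2+V-\lambda,\qquad V:=g_0+2\zeta_0g_1-g_1^2,\qquad|V|_{r/2}\le C\ep E.
$$
A gauge transformation removes $g_1-\zeta_0$. It only shifts the Bloch exponents, and so changes neither $\spec P$ nor $N_P$. Since $\lambda\ge-1/4$ and $\varkappa$ is comparable to $E$, the resulting operator satisfies the assumptions of Lemma \ref{lemma_hill} for small $\ep$.

{\it Step 4: counting eigenvalues.} Consider a Bloch fibre with a real exponent. Finite sums of exponentials form a core for $L_q$, are dense in all Sobolev spaces, and are mapped onto themselves by $b(D)$. By \eqref{eq_congruence}, the operators $v(D)^jA^*v(D)^{-j}$ with $j=0,1,2$ are close to the identity, so that $A^*$ is an automorphism of $L^2$, $H^1$, and $H^2$. By the variational principle, for every real $t$ the quadratic forms of
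$$
L_q-E-t\qquad\text{and}\qquad P-tA\,b(D)^2A^*
$$
have the same negative index. For $t=0$, this gives $N(E)=N_P(0)$. By \eqref{eq_symbols} and \eqref{eq_congruence},
$$
0\le A\,b(D)^2A^*\le Cv(D)^2\le C(P+CE^2).
$$
Taking $t=\pm\delta$ and integrating over the fibres, we obtain \eqref{eq_counting}. Finally, the last bound in \eqref{eq_symbols} gives $b(D)^{-2}\le C(L_q+CE)$. If $\dist(E,\Sigma)\ge\delta$, then $\|b(D)^{-1}(L_q-E)^{-1}b(D)^{-1}\|\le CE/\delta$. Hence $\|g\|\le CE\delta^{-1}\|(P_0(D)+S_0)g\|$ for finite sums of exponentials, and therefore for all $g\in H^2$. Together with \eqref{eq_congruence}, this proves \eqref{eq_gap_transfer}.
\end{proof}

\subsection{Proof of Theorem \ref{th_spectrum}}
Assume that $\ep\le1-E_*$, and let $E$ be the midpoint of a gap $G$. By Lemmas \ref{lemma_reduction} and \ref{lemma_hill}(2), we have $k_G\in\Gamma_0$ and $|k_G|_*\le C\log^9(CE_G/|G|)$. By \eqref{eq_group} and \eqref{eq_crude}, $E_G\le C|k_G|_*^\nu$. These two bounds imply (sp1).

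Now let $E\in\Sigma$, $0<y\le1$, and $I:=(E-y,E+y)$. By Lemmas \ref{lemma_reduction} and \ref{lemma_hill}(1),
\begin{equation}\label{eq_ids_holder}
N(E+y)-N(E-y)\le C(yE^2)^{1/3}\qquad\text{if }yE^2\le c.
\end{equation}
Among the components of $\R\setminus\Sigma$ which meet $I$, if there are any, let $G_0$ have the smallest value of $|k_G|_*$. Let $G$ be any other one. Then $k_G\ne k_{G_0}$ and $|k_G-k_{G_0}|_*\le2|k_G|_*$, so that the left hand side of \eqref{eq_ids_holder} is at least $c|k_G|_*^{-\nu}$. Whether or not the condition in \eqref{eq_ids_holder} holds, we obtain $yE^2\ge c|k_G|_*^{-3\nu}$. Since $E\le E_G\le C|k_G|_*^\nu$, it follows that $|k_G|_*\ge cy^{-1/(5\nu)}$.

By (sp1) and \eqref{eq_group}, the total length of all such gaps $G$ is at most $y/2$ for $y\le y_0$, where $y_0>0$ does not depend on $E$, $\ell$, or $\ep$. As $E\notin G_0$, one half of $I$ does not meet $G_0$. This proves \eqref{eq_homogeneous} for $y\le y_0$. Finally, (sp1) and \eqref{eq_crude} give $\sum_G|G|\le C\ep^{1/2}\le y_0/2$ for small $\ep$. Hence $|\Sigma\cap(E,E+y)|\ge y/2$ for $y\ge y_0$, which completes the proof of (sp2).\qed

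\section{Proof of Theorem \ref{th_main}}
\subsection{Existence and almost periodicity}
We use the normalization of Remark \ref{rem_normalization}. By (sp1) and \eqref{eq_crude}, the gaps of $L_{q_\ell}$ satisfy
\begin{equation}\label{eq_final_gaps}
E_G^{2s+1}|G|^\alpha\le C_s\ep^{\alpha/2}\exp(-c|k_G|_*^{1/9}).
\end{equation}
In view of \eqref{eq_group}, this gives $S_s\le C_s\ep^{\alpha/2}$, uniformly in $\ell$. Thus, if $\ep_0$ is small, Theorem \ref{th_periodic} applies to every $q_\ell$. We obtain solutions $u_\ell=f_\ell\circ\chi_\ell$ with $\sup_t\|u_\ell(t,\cdot)\|_s\le C_s\ep^{\alpha/2}$. By the equation, all their time derivatives are also bounded uniformly in $\ell$. Since $\omega$ has rationally independent components and $\widehat Q(0)=0$, we have $q_\ell\to Q(\omega\,\cdot)$ locally uniformly. Along a subsequence, $u_\ell$ therefore converges locally uniformly with all derivatives to a smooth solution $u$ of \eqref{eq_ilw2}. It has the required initial data and satisfies (3).

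For each gap $G$, choose $n(G)\in\Z^d$ with $n(G)\cdot\omega^\ell=k_G$ and $|n(G)|^\mu=|k_G|_*$. The map $G\mapsto n(G)$ is injective. It allows us to regard $\chi_\ell$ as a homomorphism into the fixed compact group $\mathbb G:=(\R/\Z)^{\Z^d}$, and $f_\ell$ as a function on $\mathbb G$. By \eqref{eq_f_lipschitz} and \eqref{eq_final_gaps},
$$
|f_\ell(\theta)-f_\ell(\theta')|\le C\sum_{n\in\Z^d}\exp(-c|n|^{\mu/9})\dist(\theta_n,\theta'_n).
$$
The functions $f_\ell$ are thus bounded and equicontinuous. Along a further subsequence, they converge uniformly to some $f\in C(\mathbb G)$. Let $\chi\colon\R^2\to\mathbb G$ be the pointwise limit of $\chi_\ell$ along a free ultrafilter on this subsequence. Then $\chi$ is a homomorphism and $u=f\circ\chi$.

The map $\theta\mapsto f(\theta+\chi(\cdot))$ from $\mathbb G$ to the space of bounded functions on $\R^2$ is continuous in the supremum norm. Its range is compact and contains all translates of $u$. Since $u$ is continuous, it is almost periodic by Bochner's criterion. This proves (1) and shows that $u$ is regular.

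\subsection{Uniqueness and quasiperiodicity in space}
Let $u_1,u_2$ be regular solutions, let $z:=u_1-u_2$, and denote by $\av{\cdot}$ the Bohr mean in $x$. By Parseval's identity, $\av{z\,\partial_x(\Lambda-2)z}=0$. Therefore
$$
\frac d{dt}\av{z^2}=-\av{z^2\,\partial_x(u_1+u_2)}.
$$
If $z(0,\cdot)=0$, Gronwall's inequality gives $\av{z^2}=0$ for all $t$. Since $z$ is almost periodic in $x$, it vanishes identically.

Suppose now that $\omega y_j$ converges in $\T^d$. The translates $u(\cdot,\cdot+y_j)$ form a precompact set in the supremum norm on $\R^2$. All their limit points are regular solutions with the same initial data, and hence coincide. The sequence of translates therefore converges uniformly. Since $\omega\R$ is dense in $\T^d$, the formula $F(t,\omega y):=u(t,y)$ defines a continuous function on $\R\times\T^d$, and
$$
\|F(t,\cdot)-F(t',\cdot)\|_{C(\T^d)}=\sup_x|u(t,x)-u(t',x)|.
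$$
Claim (2) now follows from (1).\qed

\end{document}
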